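\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\twr}{\operatorname{twr}}
\newcommand{\tp}{\operatorname{tp}}

\title{Gaps in the Ramsey growth of NIP structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the first-order structures in which all definable relations, of all arities, satisfy Ramsey's theorem with polynomial bounds. They are the NIP structures in which no formula encodes the branching of a binary tree. In every other structure, some binary or ternary relation has exponential Ramsey growth. We then show that NIP structures have such a gap at every level of the tower hierarchy: for each $r$, either every definable relation has Ramsey function at most $\twr_r(n^{C})$, or one of them has Ramsey function at least $\twr_{r+1}(n^{c})$. Thus the Ramsey growth of an NIP structure is measured by an integer, or is of unbounded tower height.
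\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a $k$-ary relation on a set. A sequence is \emph{$E$-indiscernible} if $E$ has the same truth value on all of its increasing $k$-tuples. By Ramsey's theorem, a sequence that is long enough in terms of $k$ and $n$ has an $E$-indiscernible subsequence of length $n$. The length required is measured on the scale $\twr_1(x)=x$, $\twr_{r+1}(x)=2^{\twr_r(x)}$. For arbitrary relations $\twr_k(O(n))$ terms suffice, and a tower of height at least $k-1$ is needed \cite{GRS}.

Chernikov, Starchenko and Thomas \cite{CST} studied this length for definable relations, with the aim of relating it to the model-theoretic properties of the ambient structure.

\begin{defn}[\cite{CST}]
Let $\CM$ be a structure and $\varphi(x_1,\dots,x_k)$ a formula with $|x_1|=\dots=|x_k|=d$. Then $R_\varphi(n)$ is the least $N$ such that every sequence of $N$ elements of $M^d$ has a $\varphi$-indiscernible subsequence of length $n$. For a formula $\varphi(x_1,\dots,x_k;z)$, we write $R^*_\varphi(n)$ for the maximum of this quantity over all values of the parameter $z$.
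\end{defn}

The general upper bounds are as follows. Here and below, upper bounds hold for all $n\ge 2$, lower bounds hold for all large $n$, and the constants $C,c>0$ depend on the formula.

\begin{fact}\label{fac:upper}
Let $\varphi(x_1,\dots,x_k;z)$ be a formula in $\CM$, with $k\ge2$.
\begin{enumerate}
\item \cite{MS} If $\CM$ is stable, then $R^*_\varphi(n)\le n^C$.
\item \cite{NSS} If $\CM$ is NIP and $k=2$, then $R^*_\varphi(n)\le n^C$.
\item \cite{CST,NSS} If $\CM$ is NIP, then $R^*_\varphi(n)\le\twr_{k-1}(n^C)$.
\end{enumerate}
\end{fact}

Part (2) was conjectured in \cite{CST}, where (3) was deduced from it. The constant in (2) has recently been improved in \cite{SWZ}. The true growth is also known in some particular structures.

\begin{fact}\label{fac:examples}
\begin{enumerate}
\item \cite{JT} In $(\QQ,+,<)$ every formula satisfies $R^*_\varphi(n)\le 2^{n^C}$, and the relation $x_1+x_3<2x_2$ has exponential growth.
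\item \cite{CFPSS,EMRS} In the real field, for every $k\ge3$ there is a $k$-ary formula with $R_\varphi(n)\ge\twr_{k-1}(cn)$.
\end{enumerate}
\end{fact}

Over the reals, the height of the tower becomes independent of $k$ if the variables are singletons \cite{BM,CST}, or if the defining polynomials have bounded degree \cite{AT}.

These results give sufficient conditions and examples, and they leave two basic questions open. Which structures have polynomial Ramsey growth in all arities? And which rates of growth are possible at all: can the fastest growth in a structure be $n^{\log n}$, or $2^{n^{\log n}}$? We answer the first question in general and the second for NIP structures.

Order the set $2^m$ of binary strings of length $m$ lexicographically, and let $\delta(\sigma,\tau)$ be the first position at which distinct strings $\sigma,\tau$ differ.

\begin{defn}
A structure $\CM$ \emph{encodes trees} if there is a formula $\psi(x_1,x_2,x_3)$ such that, for every $m$, there are tuples $(c_\sigma:\sigma\in 2^m)$ with
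\[
\CM\models\psi(c_\sigma,c_\tau,c_\rho)\iff\delta(\sigma,\tau)<\delta(\tau,\rho)\qquad\text{for all }\sigma<\tau<\rho.
\]
\end{defn}

\begin{thm}\label{thm:first}
For any structure $\CM$, the following are equivalent.
\begin{enumerate}
\item Every formula $\varphi(x_1,\dots,x_k;z)$, for every $k$, satisfies $R^*_\varphi(n)\le n^C$.
\item No formula with $k\le3$ satisfies $R^*_\varphi(n)\ge 2^{n/2}$ for all large $n$.
\item $\CM$ is NIP and does not encode trees.
\end{enumerate}
\end{thm}

So there is nothing between polynomial and exponential growth. Moreover, a subexponential bound for ternary relations already implies a polynomial bound in every arity.

A formula that encodes trees has the order property: fix $\tau=0101\ldots$ and let $\sigma$ and $\rho$ branch off from $\tau$ at varying positions. Hence Theorem \ref{thm:first} contains Fact \ref{fac:upper}(1). It uses Fact \ref{fac:upper}(2), and identifies the only obstacle to extending that result to all arities. Condition (3) is in the spirit of the \emph{treeless} theories of Kaplan, Ramsey and Simon \cite{KRS}, in which indiscernibles indexed by the leaves of a tree collapse to indiscernible sequences. We do not use their results.

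Our second theorem shows that the gap repeats at every height.

\begin{thm}\label{thm:all}
Let $\CM$ be NIP and $r\ge1$. Exactly one of the following holds.
\begin{enumerate}
\item Every formula $\varphi(x_1,\dots,x_k;z)$, for every $k$, satisfies $R^*_\varphi(n)\le\twr_r(n^C)$.
\item Some formula $\theta$ satisfies $R_\theta(n)\ge\twr_{r+1}(n^c)$.
\end{enumerate}
\end{thm}

Call the least $r$ for which (1) holds the \emph{Ramsey height} of $\CM$, with the value $\infty$ if there is none. If the height is $r<\infty$, then the fastest Ramsey functions in $\CM$ are of the form $\twr_r(n^{\Theta(1)})$. Stable structures have height $1$, the group $(\QQ,+,<)$ has height $2$, and the real field has height $\infty$. Both theorems concern all the formulas of a structure together: the formula giving the lower bound is usually not the one that violates the upper bound.

In Section \ref{sec:glue} we use Simon's finite-co-finite theorem \cite{Simon} to show that, for long indiscernible blocks, conditions on \emph{pairs} of blocks determine the value of a $k$-ary formula. In Section \ref{sec:first} we build a tree inside a given sequence, one level at a time. If a new level cannot be added, then these pairwise conditions can be arranged using Fact \ref{fac:upper}(2), and a long indiscernible subsequence appears. The construction resembles the substitution argument of Alon, Pach and Solymosi \cite{APS}. In Section \ref{sec:step} we prove a converse to the stepping-up construction of Erd\H{o}s and Hajnal (see \cite{GRS}): a pattern that occurs in all subsequences of length $n$ occurs in stepped-up form in all subsequences of length $2^{n^C}$. Section \ref{sec:all} combines the two.

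\section{Preliminaries on NIP and on trees}

A structure is NIP if each of its formulas, under any partition of the variables, defines a family of finite VC-dimension; see \cite{Guide}. Except in Theorem \ref{thm:first}, we assume that $\CM$ is NIP. We fix $d$ and call the elements of $M^d$ \emph{points}. Sequences may have repeated terms, and subsequences are identified with sets of positions. We write $X<Y$ if all positions of $X$ precede all positions of $Y$, and $+$ for concatenation.

The letter $\Delta$ denotes a finite set of formulas without parameters whose variables range over points, and $e\ge2$ denotes a bound on their arities. The \emph{$\Delta$-type} $\tp_\Delta(\bar a)$ of an indexed family of points records which formulas of $\Delta$ hold on which tuples of its members, in any order and allowing repetitions. For a tuple of points $Z$ we put $\tp_\Delta(\bar a/Z)=\tp_\Delta(\bar aZ)$. A sequence is \emph{$\Delta$-indiscernible} if any two subsequences of equal length have the same $\Delta$-type. This property depends only on the $\Delta$-type of the sequence and is preserved by reversal.

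\begin{rem}\label{rem:reduce}
(1) Appending the parameter to each term of a sequence shows that $R^*_\varphi\le R_{\varphi'}$, where $\varphi'(x_1z_1,\dots,x_kz_k):=\varphi(x_1,\dots,x_k;z_1)$. So in upper bounds we may assume that there are no parameters.

(2) Let $\theta(x_1,\dots,x_{2e})$ say that its arguments form a $\Delta$-indiscernible sequence. By Ramsey's theorem, a long enough $\theta$-indiscernible sequence satisfies $\theta$ on some increasing tuple. It then satisfies $\theta$ on all of them, and so is $\Delta$-indiscernible. Thus a lower bound for $\Delta$ gives one for the single formula $\theta$.
\end{rem}

\begin{fact}[Sauer--Shelah; see \cite{Guide}]\label{fac:SS}
For all $\Delta$ and $s$ there is $c$ such that the number of $\Delta$-types of $s$-tuples over any $q$ points is at most $(q+2)^c$.
\end{fact}

\begin{fact}[Vapnik--Chervonenkis; see \cite{AB}]\label{fac:VC}
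There is an absolute constant $A$ with the following property. Let $\mathcal F$ be a family of VC-dimension at most $D\ge1$ on a finite set with a probability measure $\mu$, and let $0<\varepsilon\le\frac12$. For every $p\ge AD\varepsilon^{-3}$ there is a sequence of $p$ elements in which each $F\in\mathcal F$ has frequency within $\varepsilon$ of $\mu(F)$.
\end{fact}

We call such a sequence an \emph{$\varepsilon$-sample}. Next is the form in which we use \cite{NSS}.

\begin{fact}\label{fac:NSS}
For all $\Delta,s,q$ there is $C$ such that, for every $q$-tuple of points $Z$ and every $n\ge2$, any sequence of $n^C$ $s$-tuples of points has a subsequence $t_1,\dots,t_n$ for which $\tp_\Delta(t_it_j/Z)$ is the same for all $i<j$.
\end{fact}

Indeed, given one formula $\psi$, join positions $i<j$ when $\psi(t_i,t_j;Z)$ holds. Each neighborhood in this graph is a Boolean combination of intervals, an instance of $\psi$, and an instance of $\psi$ with its first two arguments exchanged. So the VC-dimension of the graph is bounded in terms of $\psi$, and by \cite{NSS} it has a clique or independent set of polynomial size. Repeat this for each of the finitely many formulas that make up the $\Delta$-type.

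The next two lemmas use standard arguments. The first is the minimax step in the $(p,q)$-theorem for VC-classes \cite{Mat}, which was applied to NIP theories in \cite{CS}. The second is a variant of the regularity lemma for bounded VC-dimension (cf.\ \cite{FPS}).

\begin{lem}\label{lem:universal}
For every formula $\gamma(x;y)$ and $\varepsilon\in(0,1)$ there are $p,g$ with the following property. Let $\CA\subseteq M^{|x|}$ and $\CZ\subseteq M^{|y|}$ be finite and non-empty. Suppose that for any $z_1,\dots,z_p\in\CZ$ some $a\in\CA$ satisfies $\bigwedge_i\gamma(a;z_i)$. Then there are $a_1,\dots,a_g\in\CA$ such that, for every $z\in\CZ$, the formula $\gamma(a_i;z)$ holds for at least $(1-\varepsilon)g$ indices $i$.
\end{lem}

\begin{proof}
Given a probability measure on $\CZ$, apply the hypothesis to an $\varepsilon/2$-sample for the sets $\gamma(a;\CZ)$. This yields an $a$ for which $\gamma(a;\CZ)$ has measure at least $1-\varepsilon/2$. By the minimax theorem, there is a probability measure on $\CA$ giving every set $\gamma(\CA;z)$ measure at least $1-\varepsilon/2$. Let $a_1,\dots,a_g$ be an $\varepsilon/2$-sample for these sets.
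\end{proof}

\begin{lem}\label{lem:blocks}
For every $\varphi(x_1,\dots,x_k)$ there is $C$ such that, for $n\ge2$, every sequence of $n^C$ points has subsequences $X_1<\dots<X_n$ of length $n$ with $\varphi$ constant on $X_{i_1}\times\dots\times X_{i_k}$ whenever $i_1<\dots<i_k$.
\end{lem}

\begin{proof}
Divide the set $V$ of positions into equal intervals $V_1<\dots<V_n$, and put $\varepsilon=1/(4kn^{3k})$. For each $a\le k$, consider the sets of tuples in $V^{k-1}$ that distinguish two given points when these are placed in the $a$-th argument of $\varphi$. Take an $\varepsilon$-sample for these sets under the uniform measure. Partition $V$ by $\{\varphi\}$-type over the entries of the $k$ samples. By Facts \ref{fac:SS} and \ref{fac:VC} there are $K\le n^{O(1)}$ classes. Two members of a class are distinguished, in any given argument, by at most an $\varepsilon$ fraction of $V^{k-1}$.

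Independently for each $i$, choose the intersection of $V_i$ with a class, with probability proportional to its size, and then choose $n$ independent uniform elements $x_{i,1},\dots,x_{i,n}$ of this intersection. Each $x_{i,s}$ is uniform in $V_i$. So for $i_1<\dots<i_k$, changing one index $s_a$ in $\varphi(x_{i_1,s_1},\dots,x_{i_k,s_k})$ changes the truth value with probability at most $\varepsilon n^{k-1}$. There are at most $kn^{2k+1}$ such events, so their total probability is at most $1/4$. Also $\Pr[x_{i,s}=x_{i,s'}]\le K/|V_i|$ for $s\ne s'$. For large $C$, therefore, some outcome has no such change and no repeated position.
\end{proof}

For a finite linear order $I$, we order the set $2^I$ of \emph{leaves} lexicographically and define $\delta(\sigma,\tau)\in I$ as before. The elements of $I$ are \emph{levels}, and proper initial segments of leaves are \emph{nodes}. The \emph{word} of $B=\{\sigma_0<\dots<\sigma_s\}$ is $(\delta(\sigma_0,\sigma_1),\dots,\delta(\sigma_{s-1},\sigma_s))$. The set $B$ spans an ordered binary tree, whose branching nodes are the longest common initial segments of pairs from $B$. The isomorphism type of this tree is the \emph{shape} of $B$. A \emph{subtree of height $H$} is a set of leaves with the same shape as $2^H$.

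\begin{lem}\label{lem:count}
Suppose that $S\subseteq2^I$ contains no subtree of height $H\ge1$, and that each branch of the tree spanned by $S$ has at most $t$ branching nodes. Then $|S|\le(t+1)^H$.
\end{lem}

\begin{proof}
If $t=0$ or $H=1$, then $|S|\le1$. Otherwise split $S$ at its first branching node. One of the two parts has no subtree of height $H-1$, so by induction $|S|\le t^H+t^{H-1}$.
\end{proof}

\section{Gluing indiscernible sequences}\label{sec:glue}

In the next fact, and in the proof that follows it, we work in a saturated elementary extension of $\CM$, and indiscernibility refers to all formulas.

\begin{fact}[Finite-co-finite theorem {\cite[Theorem 3.30]{Simon}}]\label{fac:fcf}
Let $I_1+I_2+I_3$ be an indiscernible sequence in an NIP theory, with $I_1$ and $I_3$ infinite. Suppose that $I_1+I_3$ is indiscernible over a tuple $a$. Then for every formula $\chi(x;a)$, the set of terms of $I_2$ that satisfy it is finite or co-finite in $I_2$.
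\end{fact}

\begin{lem}\label{lem:glue}
For every $\varphi(x_1,\dots,x_k)$ with $k\ge2$ there are a finite $\Delta\ni\varphi$ and $h\ge k$ with the following property. Let $L,B_1,\dots,B_k$ be sequences of $h$ points such that
\begin{enumerate}
\item $L+B_i+B_{i+1}$ is $\Delta$-indiscernible for each $i<k$;
\item $\varphi$ has a constant truth value on $B_1\times\dots\times B_k$.
\end{enumerate}
Then this is also the truth value of $\varphi$ on the increasing $k$-tuples from $L$.
\end{lem}

\begin{proof}
Suppose not. By compactness there are sequences $L,B_1,\dots,B_k$ indexed by $\QQ$ such that each $L+B_i+B_{i+1}$ is indiscernible, and $\varphi$ has one truth value on $B_1\times\dots\times B_k$ and the other on the increasing tuples from $L$. These conditions are expressed by formulas that hold for all choices of increasing tuples from the $k+1$ sequences. By Ramsey's theorem and compactness, we may therefore assume that the sequences are mutually indiscernible, that is, each is indiscernible over the others.

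We show by downward induction on $i$ that $L+B_i+\dots+B_k$ is indiscernible. The case $i=1$ is the desired contradiction, and the case $i=k-1$ is given. Assume the statement for $i+1$, and take increasing tuples $\bar l$ from $L$, $\bar b$ from $B_i$, and $\bar c$ from $B_{i+1}+\dots+B_k$. Let $L'$ be the part of $L$ after $\bar l$, and $B'$ the part of $B_{i+1}$ before $\bar c$. Both have order type $\QQ$. The sequence $L'+B_i+B'$ is indiscernible, and by the inductive hypothesis $L'+B'$ is indiscernible over $\bar l\bar c$.

From $L'$, from $B_i$, and from each of two successive intervals of $B'$, choose a $\QQ$-indexed sequence of increasing $|\bar b|$-tuples, each tuple lying entirely before the later ones. Call these sequences $I_1,J,J',I_3$. Fact \ref{fac:fcf} applies with $I_2=J+J'$ and $a=\bar l\bar c$. Any formula over $\bar l\bar c$ is constant on $J$ by mutual indiscernibility, and constant on $J'$ by the inductive hypothesis. So the two constants agree.

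Hence $\bar l\bar b\bar c$ has the same type as $\bar l\bar b'\bar c$ for any $\bar b'\in J'$. The latter is an increasing tuple from $L+B_{i+1}+\dots+B_k$, which completes the induction.
\end{proof}

\section{The gap between polynomial and exponential growth}\label{sec:first}

Fix a formula $\varphi(x_1,\dots,x_k)$ without parameters, with $k\ge2$, and fix $\Delta$ and $h$ as in Lemma \ref{lem:glue}. A \emph{tree of height $m$} in a sequence $X$ is a subsequence $T=(a_\sigma:\sigma\in2^m)$, indexed in lexicographic order. For $B\subseteq2^m$ we write $T[B]$ for the corresponding subsequence.

\begin{defn}
Let $T$ be a tree of height $m$ and $Z$ a tuple of points.
\begin{enumerate}
\item $T$ is \emph{uniform over $Z$} if, for non-empty $B$, the type $\tp_\Delta(T[B]/Z)$ depends only on the word of $B$.
\item Let $u$ be a node of length $j$. An \emph{obstruction over $Z$ at $u$} consists of a sequence $L$ of $h$ points and $h$-element sets $B_1,\dots,B_k\subseteq2^{m-j-1}$ such that
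\[
L+T[u0B_i]+T[u1B_{i+1}]\quad\text{is $\Delta$-indiscernible for all }i<k.
\]
Here each term of $L$ must be an entry of $Z$, or some $a_\sigma$ with $\sigma$ preceding all leaves that extend $u$.
\item $T$ is \emph{good over $Z$} if it is uniform over $Z$ and has no obstruction over $Z$ at any node.
\end{enumerate}
\end{defn}

Goodness is preserved when entries are removed from $Z$. For fixed $m$ and $|Z|$, it is expressed by a formula in $T$ and $Z$.

\begin{lem}\label{lem:good}
For all $m,q$ there is $C$ with the following property. Let $n\ge2$, and let $X$ be a sequence of at least $n^C$ points with no $\varphi$-indiscernible subsequence of length $n$. Then for every $q$-tuple of points $Z$, some tree of height $m$ in $X$ is good over $Z$.
\end{lem}

\begin{proof}
We use induction on $m$, for all $q$ at once. The case $m=0$ is trivial. Assume the statement for $m$, fix $q$, and choose constants in the following order.
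\begin{itemize}
\item Choose $s$ so that any coloring of the pairs from an $s$-element set by $\Delta$-types of $(2^{m+1}+q)$-tuples has a monochromatic subset of size $k+1$.
\item Put $q'=q+(s-1)2^m$. Take $p,g$ from Lemma \ref{lem:universal}, applied with $\varepsilon=1/(2s)$ to the formula saying that a tree of height $m$ is good over a $q'$-tuple.
\item Let $C_1$ be given by the inductive hypothesis for $m$ and $pq'$.
\item By Fact \ref{fac:NSS}, choose $C_2$ so that any $n^{C_2}$ tuples of $g2^m$ points include $\max(n,s)$ tuples whose increasing pairs all have the same $\Delta$-type over a given $q$-tuple.
\end{itemize}
For large $C$, Lemma \ref{lem:blocks} gives $n^{C_2}$ successive subsequences $X_i$ of $X$, each of length at least $n^{C_1}$, with $\varphi$ constant on every product $X_{i_1}\times\dots\times X_{i_k}$, $i_1<\dots<i_k$.

Let $\CZ$ be the set of $q'$-tuples with entries from $X$ or $Z$. By the inductive hypothesis, for any $p$ members of $\CZ$ some tree of height $m$ in $X_i$ is good over all of them. So Lemma \ref{lem:universal} provides a list $t_i=(T_i^1,\dots,T_i^g)$ of trees in $X_i$ such that, over each member of $\CZ$, at most $g/(2s)$ of the listed trees fail to be good. By the choice of $C_2$, there is a set $\Omega$ of $\max(n,s)$ indices such that
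\begin{equation}\label{eq:pairs}
\tp_\Delta(t_it_j/Z)\text{ is the same for all }i<j\text{ in }\Omega.
\end{equation}

Take $s$ indices from $\Omega$, and for each of them choose a listed tree independently and uniformly at random. Conditionally on the other choices, a chosen tree fails to be good over $Z$ together with the other $s-1$ trees with probability at most $1/(2s)$. So there is a choice in which none of them fails. By the choice of $s$, the chosen trees include $T_0<T_1<\dots<T_k$ such that
\begin{equation}\label{eq:chain}
\tp_\Delta(T_aT_b/Z)\text{ is the same for all }a<b.
\end{equation}
Let $\alpha_a$ be the position of $T_a$ in its list. Comparing the pairs $T_0T_2$ and $T_1T_2$ shows that $\tp_\Delta(T_0/Z)=\tp_\Delta(T_1/Z)$. We claim that the tree $T=T_0+T_1$, of height $m+1$, is good over $Z$.

\emph{Uniformity.} Consider two sets of leaves with the same word. If the word does not contain the first level, then each set lies in one half of $T$. Their types over $Z$ agree because $T_0$ and $T_1$ are uniform and have the same type over $Z$. Otherwise both sets meet both halves, their left parts have the same word, and so do their right parts. We can exchange the left parts because $T_0$ is uniform over $ZT_1$, and then the right parts because $T_1$ is uniform over $ZT_0$.

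\emph{Obstructions.} An obstruction at a node other than the root would be an obstruction in $T_0$ over $Z$, or in $T_1$ over $ZT_0$. So suppose that $L,B_1,\dots,B_k$ is an obstruction at the root. Then all terms of $L$ come from $Z$. By \eqref{eq:chain}, the sequence $L+T_a[B_a]+T_{a+1}[B_{a+1}]$ is $\Delta$-indiscernible for $1\le a<k$. By \eqref{eq:pairs}, so is
\[
L+T_i^{\alpha_a}[B_a]+T_j^{\alpha_{a+1}}[B_{a+1}]\qquad\text{for all }i<j\text{ in }\Omega.
\]
Now let $i_1<\dots<i_k$ be any indices in $\Omega$. Lemma \ref{lem:glue} applies to $L$ and the sequences $T_{i_a}^{\alpha_a}[B_a]\subseteq X_{i_a}$. It shows that the value of $\varphi$ on $X_{i_1}\times\dots\times X_{i_k}$ equals its value on $L$, and so does not depend on the indices. Taking one term from each $X_i$, $i\in\Omega$, we obtain a $\varphi$-indiscernible subsequence of length at least $n$. This is a contradiction.
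\end{proof}

We now remove the dependence on the levels.

\begin{prop}\label{prop:tree}
For every $m$ there is $C$ with the following property. Let $n\ge2$, and let $X$ be a sequence of at least $n^C$ points with no $\varphi$-indiscernible subsequence of length $n$. Then $X$ contains a tree $T$ of height $m$ such that
\begin{enumerate}
\item $\tp_\Delta(T[B])$ depends only on the shape of $B$;
\item $T[B]$ is not $\Delta$-indiscernible for any subtree $B$ of height $h+1$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:good}, take a tree $T'$ in $X$ that is good over the empty tuple and whose height is large in terms of $m$, $k$, $h$ and $\Delta$. Its types depend only on words. By Ramsey's theorem there is a set $\Lambda$ of $2^m+(k+1)h$ levels with the following property: for sets of at most $e$ leaves whose words have letters in $\Lambda$, the $\Delta$-type depends only on the order relations among the letters. The same then holds for sets of any size. Indeed, a $\Delta$-type is determined by subsets of size at most $e$, and the word of a subset is obtained by taking minima of consecutive letters.

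List the nodes of $2^m$ in preorder: each node comes before the nodes in its left half, and these come before the nodes in its right half. Assign to them levels $\lambda(v)\in\Lambda$, increasing along this list. For $\sigma\in2^m$, let $\hat\sigma$ be the leaf of $T'$ with a $1$ exactly at those levels $\lambda(v)$ for which $\sigma$ extends $v1$. If $\sigma<\tau$ branch at $v$, then $\hat\sigma<\hat\tau$ and $\delta(\hat\sigma,\hat\tau)=\lambda(v)$. Let $T$ be the tree formed by the terms of $T'$ at the leaves $\hat\sigma$. The shape of a set determines the preorder of its branching nodes, so (1) holds.

Suppose that $T$ is $\Delta$-indiscernible on a subtree of height $h+1$. In that subtree, choose $h$ leaves with an increasing word in the left half, and likewise in each of the two halves of the right half. In $T'$, these $3h$ leaves have a word of the form
\begin{equation}\label{eq:word}
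(J,\,j,\,J',\,j',\,J''),\qquad j<J<j'<J'<J'',
\end{equation}
where $J,J',J''$ are increasing strings of $h-1$ levels. Hence $T'$ is $\Delta$-indiscernible on \emph{every} set whose word has the form \eqref{eq:word} with letters in $\Lambda$.

Choose $j<J_0<j'<J_1<\dots<J_k$ in $\Lambda$, where each $J_i$ consists of $h-1$ levels. Let $B_i$ consist of the $h$ strings whose $1$'s occupy exactly an initial segment of $J_i$; its word is $J_i$. Let $u$ be the node of length $j'-1$ with a single $1$, at level $j$, and let $L=T'[B_0]$. Regard $B_1,\dots,B_k$ as sets of strings on the levels after $j'$. For $1\le i<k$, the set $B_0\cup u0B_i\cup u1B_{i+1}$ has the word $(J_0,j,J_i,j',J_{i+1})$. So $L,B_1,\dots,B_k$ is an obstruction at $u$, contrary to the goodness of $T'$.
\end{proof}

We can now prove the first theorem.

\begin{proof}[Proof of Theorem \ref{thm:first}]
Clearly (1) implies (2).

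Suppose that (3) fails. If a formula $\chi(x;y)$ has the independence property, then for any graph on $\{1,\dots,N\}$ we can choose $a_i,b_j$ so that $\chi(a_i;b_j)$ holds exactly when $ij$ is an edge. The resulting binary formula on the pairs $(a_i,b_i)$ has Ramsey function greater than $2^{n/2}$, by Erd\H{o}s's bound for graphs (see \cite{GRS}). If $\psi$ encodes trees, then a $\psi$-indiscernible subsequence of $(c_\sigma:\sigma\in2^m)$ has a strictly monotone word, and so has at most $m+1$ terms. Thus $R_\psi(n)>2^{n-2}$. In both cases (2) fails.

Finally, suppose that $\CM$ is NIP and (1) fails for some $\varphi$. We may assume that $k\ge2$ and, by Remark \ref{rem:reduce}, that $\varphi$ has no parameters. Then trees as in Proposition \ref{prop:tree} exist for every height. Given $m>h$, take one of height $e+m+e$, say $(a_\eta)$. It is not $\Delta$-indiscernible, so for some $s\le e$ two shapes with $s$ leaves have different $\Delta$-types. Any two shapes with $s$ leaves are connected by \emph{rotations}, which replace a part $((A,B),D)$ by $(A,(B,D))$ or conversely. So there are two shapes with different $\Delta$-types that differ by a single rotation.

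Number their leaves $1,\dots,s$. Choose $p_1,\dots,p_s\in2^e$ that coincide on $A\cup B\cup D$ and realize the shape in which this part is contracted to one leaf. Choose $q_1,\dots,q_s\in2^e$ that realize the shapes $A$, $B$ and $D$ on these three sets of indices, and are arbitrary elsewhere. Put
\[
c_\sigma=(a_{p_i\sigma q_i}:i\le s)\qquad(\sigma\in2^m).
\]
Given $\sigma<\tau<\rho$, form an $s$-tuple by taking its $i$-th entry from $c_\tau$ if $i\in B$, from $c_\rho$ if $i\in D$, and from $c_\sigma$ otherwise. The corresponding leaves are increasing. They have the shape containing $(A,(B,D))$ if $\delta(\sigma,\tau)<\delta(\tau,\rho)$, and the other shape if not. A Boolean combination $\psi$ of formulas from $\Delta$ distinguishes the two types. Only finitely many formulas $\psi$ arise in this way, so one of them works for arbitrarily large $m$, and hence for all $m$. Thus $\CM$ encodes trees.
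\end{proof}

\begin{rem}
The formula $\psi$ may use longer tuples than $\varphi$. If we allow higher arity instead, the gap already appears on $M^d$. By Lemma \ref{lem:count}, the tree in Proposition \ref{prop:tree} has no $\Delta$-indiscernible subsequence longer than $(m+1)^{h+1}$. So in an NIP structure, either all formulas on $M^d$ have polynomial growth, or one of them has growth at least $2^{n^c}$.
\end{rem}

\section{Stepping up inside a sequence}\label{sec:step}

In this section $\Delta$ is an arbitrary finite set of formulas.

\begin{defn}
A \emph{pattern} on a finite linear order $I$ is a set $\CP$ of $\Delta$-types of $I$-indexed families of points. A family indexed by $J\subseteq I$ is \emph{$\CP$-admissible} if its $\Delta$-type is the restriction of a member of $\CP$. A sequence $X$ \emph{forces $\CP$ at length $n$} if every subsequence of $X$ of length $n$ has a further subsequence which, indexed by $I$ in increasing order, has its type in $\CP$.
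\end{defn}

\begin{defn}
A \emph{right comb} in $2^I$ with level set $J=\{j_1<\dots<j_s\}$ is a sequence $\sigma_1<\dots<\sigma_{s+1}$ with $\delta(\sigma_i,\sigma_{i+1})=j_i$. A \emph{left comb} is defined in the same way, with $\sigma_1>\dots>\sigma_{s+1}$. The \emph{trace} of a family $(a_\sigma)$ on a comb is the $J$-indexed family $j_i\mapsto a_{\sigma_i}$.

For a pattern $\CP$ on $I$, the pattern $\CP^+$ on $2^I$ consists of the types of those families whose traces on all right combs are $\CP$-admissible. The pattern $\CP^-$ is defined likewise with left combs.
\end{defn}

\begin{prop}\label{prop:step}
For all $\Delta$ and $I$ there is $C$ such that, if $X$ forces a pattern $\CP$ on $I$ at length $n\ge2$, then $X$ forces $\CP^+$ at length $2^{n^C}$.
\end{prop}

We first find a tree in which the type of a trace depends only on the branching nodes of the comb. A \emph{chain} is a sequence of nodes $v_1,\dots,v_s$ in which each $v_{i+1}$ extends $v_i1$. A \emph{selection} for this chain in a tree $(a_\sigma)$ is a tuple $(a_{\sigma_1},\dots,a_{\sigma_s})$ with each $\sigma_i$ extending $v_i0$. The tree is \emph{modular over $Z$} if any two selections for the same chain have the same $\Delta$-type over $Z$.

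\begin{lem}\label{lem:modular}
There is $C=C(\Delta)$ such that every sequence of $2^{C\ell^2}$ points contains a tree of height $\ell$ that is modular over the empty tuple.
\end{lem}

\begin{proof}
We may assume that $\ell$ is large in terms of $\Delta$. Put $w=2^{(e+1)\ell}$. We prove by induction on $t\le\ell$ that, if $|Z|\le(\ell-t)w^2$, then every sequence of at least $2^{C\ell t}$ points contains a tree of height $t$ that is modular over $Z$. This is trivial for $t=0$. For $t>0$, divide the sequence into halves $Y_0<Y_1$.

For a family $T$ of points indexed by $2^{t-1}$, let $F_T$ be the set of $y\in Y_0$ such that $T$ is not modular over $Zy$. If $W\subseteq Y_0$ has size $w$, then $F_T\cap W$ is determined by $\tp_\Delta(T/ZW)$. This type is determined by the types of the at most $2^{e\ell}$ $e$-tuples from $T$. By Fact \ref{fac:SS}, the number of possibilities is at most
\[
(\ell w^2+w+2)^{c2^{e\ell}}<2^w.
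\]
So the family of all the sets $F_T$ has VC-dimension less than $w$. By Fact \ref{fac:VC}, it has a $\frac12$-sample $U$ in $Y_0$ of size at most $w^2$.

By induction, $Y_1$ contains a tree $T_1$ of height $t-1$ that is modular over $ZU$. Then $F_{T_1}$ misses $U$, so it contains at most half of $Y_0$. The points of $Y_0\setminus F_{T_1}$ realize at most $2^{O(\ell)}$ $\Delta$-types over $ZT_1$. Let $Y$ be the largest class of points of equal type. If $C$ is large enough, then by induction $Y$ contains a tree $T_0$ of height $t-1$ that is modular over $Z$.

We check that $T_0+T_1$ is modular over $Z$. A chain that does not start at the root stays in one half, so there is nothing to prove for it. For a chain starting at the root, two selections have the form $(y,\bar b)$ and $(y',\bar b')$, with $y,y'\in Y$ and $\bar b,\bar b'$ in $T_1$. Then
\[
\tp_\Delta(y\bar b/Z)=\tp_\Delta(y\bar b'/Z)=\tp_\Delta(y'\bar b'/Z),
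\]
since $T_1$ is modular over $Zy$, and $y,y'$ have the same type over $ZT_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Identify $I$ with $\{1,\dots,p\}$, and put
\[
\ell=n+(p+1)(n+1)^p+1.
\]
By Lemma \ref{lem:modular}, it suffices to find a subsequence of type in $\CP^+$ inside any modular tree of height $\ell$ in $X$. Call a chain indexed by a subset of $I$ \emph{admissible} if its selections are $\CP$-admissible. Subchains of admissible chains are admissible.

A \emph{task} is a pair $(\bar v,j)$, where $1\le j\le p+1$ and $\bar v$ is a chain indexed by a subset of $\{1,\dots,j-1\}$. Let $w$ be a string that extends $v1$ for each node $v$ of $\bar v$. The task is \emph{solvable below $w$} if there is a subtree of height $p-j+1$, all of whose leaves extend $w$, with the following property. Name the levels of this subtree $j,\dots,p$. Then for each of its right combs, including those with empty level set, the chain $\bar v$ followed by the branching nodes of the comb is admissible. A solution of the task $(\emptyset,1)$ is exactly what we need.

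We construct a chain $u_1,\dots,u_n$ by moving a node $w$ down from the root. Suppose that $u_1,\dots,u_{i-1}$ have been chosen, and consider the tasks whose chains are formed from these nodes. If one of them is solvable below $w$ but not below $w0$, replace $w$ by $w0$. Otherwise put $u_i=w$ and replace $w$ by $w1$. A task that causes a move to the left is not solvable below any later position of $w$, so it causes no further move. At most $(p+1)(n+1)^p$ tasks are ever considered. Hence the construction finishes within the tree, and it gives the following property:
\begin{equation}\label{eq:left}
\begin{gathered}
\text{a task formed from $u_1,\dots,u_{i-1}$ that is solvable below $u_i$}\\
\text{is also solvable below $u_i0$.}
\end{gathered}
\end{equation}

A selection for $u_1,\dots,u_n$ is a subsequence of $X$ of length $n$. Since $X$ forces $\CP$ at this length, there is an admissible subchain $w_1,\dots,w_p$ indexed by $I$. Put $w_{p+1}=w_p1$. We show by downward induction on $j$ that, for every $J\subseteq\{1,\dots,j-1\}$, the task $((w_i)_{i\in J},j)$ is solvable below $w_j$.

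For $j=p+1$, any leaf extending $w_{p+1}$ is a solution. Let $j\le p$. By induction, the task $((w_i)_{i\in J\cup\{j\}},j+1)$ has a solution $S_1$ below $w_{j+1}$, and hence below $w_j1$. The task $((w_i)_{i\in J},j+1)$ is also solvable below $w_{j+1}$, and hence below $w_j$. By \eqref{eq:left}, it has a solution $S_0$ below $w_j0$.

The union $S_0\cup S_1$ is a subtree whose first branching node is $w_j$. A right comb that uses level $j$ has one leaf in $S_0$ and continues with a right comb in $S_1$, so it is covered by the choice of $S_1$. A comb inside $S_0$ is covered by the choice of $S_0$. For a comb inside $S_1$, omit $w_j$ from the admissible chain provided by $S_1$. This completes the induction, and the case $j=1$ proves the proposition.
\end{proof}

\section{The higher gaps}\label{sec:all}

\begin{proof}[Proof of Theorem \ref{thm:all}]
The two alternatives clearly exclude each other. Suppose that (1) fails for $\varphi$, which we may assume has no parameters. Then for every $C$ there are $n\ge2$ and a sequence $X$ of length $\twr_r(n^C)$ with no $\varphi$-indiscernible subsequence of length $n$.

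Apply Proposition \ref{prop:tree} to $\varphi$, and also to $\varphi$ with its variables in reverse order. Let $\Delta$ be the union of the two sets of formulas involved, and let $H$ be the larger of the two values of $h+1$. Neither $\Delta$ nor $H$ depends on the integer $m\ge2$ that we now fix.

Put $I_1=\{1,\dots,m\}$ and $I_{s+1}=2^{I_s}$, so that $|I_s|=\twr_s(m)$. For $2\le s\le r+1$ and each string $w$ of signs of length at most $s-2$, we define a pattern $\CP_s^w$ on $I_s$:
\begin{itemize}
\item $\CP_s^{\emptyset}$ consists of the types of families that are not $\Delta$-indiscernible on any subtree of height $H$;
\item $\CP_s^{+w}=(\CP_{s-1}^w)^+$ and $\CP_s^{-w}=(\CP_{s-1}^w)^-$.
\end{itemize}

\begin{claim}\label{cl:forced}
There is $C$, depending on $m$, with the following property. Suppose that $X$ has no $\varphi$-indiscernible subsequence of length $n\ge2$. Then both $X$ and its reverse force $\CP_s^w$ at length $\twr_{|w|+1}(n^C)$.
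\end{claim}

\begin{proof}
For $w=\emptyset$ this is Proposition \ref{prop:tree}(2). Suppose that both sequences force $\CP$ at length $N$. By Proposition \ref{prop:step}, both force $\CP^+$ at length $2^{N^{C'}}$. Exchanging $0$ and $1$ in all strings reverses the lexicographic order, preserves $\delta$, and interchanges right and left combs. So a copy of $\CP^+$ in one of the two sequences is, after reindexing, a copy of $\CP^-$ in the other. The claim follows by induction on $|w|$.
\end{proof}

For $s=r+1$ we have $|w|+1\le r$. By Claim \ref{cl:forced} and our assumption on $\varphi$, for each of the $2^r-1$ strings $w$ there is a family $(a^w_\sigma:\sigma\in I_{r+1})$ with type in $\CP^w_{r+1}$.

\begin{claim}\label{cl:small}
Let $2\le s\le r+1$ and $S\subseteq I_s$. Suppose that for every $w$ of length at most $s-2$ there is a $\CP_s^w$-admissible, $\Delta$-indiscernible family indexed by $S$. Then $|S|\le m^{C_s}$, where $C_s$ depends only on $s$ and $H$.
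\end{claim}

\begin{proof}
The family for $w=\emptyset$ shows that $S$ contains no subtree of height $H$. Let $b$ be the largest number of levels of a comb in $S$. A branch with $t$ branching nodes turns in the same direction at $t/2$ or more of them, and these nodes give a comb. So $t\le2b$, and Lemma \ref{lem:count} gives $|S|\le(2b+1)^H$.

If $s=2$, then $b\le m$. Let $s>2$, and take a comb in $S$ with level set $J\subseteq I_{s-1}$. Let $\epsilon$ be $+$ for a right comb and $-$ for a left comb. For each $w$ of length at most $s-3$, the trace on this comb of the family for $\epsilon w$ is $\CP^w_{s-1}$-admissible. It is also $\Delta$-indiscernible, being a subsequence of that family or the reverse of one. By induction $|J|\le m^{C_{s-1}}$. Hence $b\le m^{C_{s-1}}$, and the claim follows.
\end{proof}

Let $c_\sigma=(a^w_\sigma)_w$, a tuple of $2^r-1$ points. Let $\Delta^*$ consist of the formulas of $\Delta$ applied to each of these coordinates separately; it does not depend on $m$. The sequence $(c_\sigma:\sigma\in I_{r+1})$ has length $\twr_{r+1}(m)$. By Claim \ref{cl:small}, it has no $\Delta^*$-indiscernible subsequence longer than $m^{C_{r+1}}$. Since $m$ was arbitrary, Remark \ref{rem:reduce}(2) yields a formula $\theta$ with $R_\theta(n)\ge\twr_{r+1}(n^c)$ for all large $n$.
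\end{proof}

\begin{rem}
Iterated trees should provide examples of every finite height. We only sketch this, and nothing above depends on it. Let $Q_1=\QQ$, and let $Q_{s+1}$ be the set of finitely supported functions $Q_s\to\QQ$, ordered lexicographically. Consider $(Q_1,\dots,Q_r)$ with the orders and the maps $\delta$. This structure eliminates quantifiers and is NIP. It contains the sets $I_1,\dots,I_r$, which gives height at least $r$. For the upper bound, apply Fact \ref{fac:upper}(3) with $k=3$. At the cost of one exponential, it gives a subsequence on which each value of $\delta$ between top-sort coordinates of the $i$-th and $j$-th terms depends on only one of $i,j$. This reduces $r$ to $r-1$.
\end{rem}

We conclude with two questions that our methods leave open. The case $r=1$ of each is answered by Theorem \ref{thm:first}.

\begin{prob}
Does Theorem \ref{thm:all} hold without the assumption that $\CM$ is NIP?
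\end{prob}

\begin{prob}
In Theorem \ref{thm:all}(2), can $\theta$ always be taken to have arity $r+2$? By Fact \ref{fac:upper}(3), no smaller arity is possible.
\end{prob}

\end{document}
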